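# Finite-time stabilization from coordinate-wise increase of polynomial energy functions, and applications to fictitious play

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study trajectories whose entries never decrease, and in which an entry grows only while the corresponding partial derivative of a polynomial energy is the largest. We prove that after a finite time each entry either stays constant forever or keeps a largest partial derivative forever. This settles a 1998 conjecture of Harris on weighted potential games. Along every continuous-time fictitious play the Nash gap is $O(1/t)$, as conjectured. The distance to the set of equilibria is also $O(1/t)$ with two players, but no polynomial rate is valid for all three-player games. For discrete-time fictitious play we obtain a Nash gap of $O(\log t/t)$ with two players, and of $O(\sqrt{\log t/t})$ with any number of players.

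**Index terms:** Lyapunov methods; Learning in games; Potential games; Semialgebraic geometry.

## I. Introduction

Let $f$ be a polynomial on $\mathbb R^n$. For a nonzero $y\in\mathbb R^n_+$, write $|y|=\sum_j y_j$ and $p=y/|y|$, and define the *energy*, the *lags* and the *gap* by
$$
V(y)=f(p),\qquad \ell_j(y)=\max_i\partial_if(p)-\partial_jf(p),\qquad G(y)=\sum_j p_j\ell_j(y).
$$
We study absolutely continuous trajectories $y:[1,\infty)\to\mathbb R_+^n$ with $|y(t)|=t$ such that, almost everywhere,
$$
\dot y_j\ge 0\quad\text{and}\quad \dot y_j\,\ell_j(y)=0,\qquad j=1,\dots,n. \tag{1}
$$
An entry may thus grow only while its lag is zero, and ties may be resolved in any way. We show that every such trajectory stabilizes in finite time: from some moment on, a fixed set of entries has zero lag and all other entries are constant. In particular $G(y(t))=O(1/t)$.

Condition (1) describes fictitious play [2], in which each player of a game best responds to the average past play of the others. Monderer and Shapley [3] proved that the discrete-time process approaches the set of equilibria in games with identical interests, without a rate. Harris [4] proved that the continuous-time process converges at rate $1/t$ in two-player zero-sum games, and that it converges, though not uniformly, in weighted potential games. He conjectured that each continuous-time fictitious play of a weighted potential game converges at rate $1/t$, both in payoff terms and in strategy terms.

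The strongest results on this conjecture known to us are those of Swenson, Murray and Kar [5], [6]. They obtain the rate for regular potential games and almost every initial condition, by showing that such paths converge to a strict pure equilibrium. This leaves out the degenerate games and, in every game, the paths that approach mixed equilibria. In discrete time, Panageas et al. [7] showed that reaching an approximate equilibrium can take a time exponential in the number of actions. That result concerns the transient, and we know of no asymptotic rate valid for all potential games.

The usual energy arguments fall short of the conjecture. Along (1) one has $t\frac{d}{dt}V=G$, so bounds on the energy, including those given by Łojasiewicz-type inequalities [8], control only time averages of $G$. They do not exclude infinitely many short bursts during which $G$ is much larger than $1/t$. Linearization is not available either, because the dynamics is discontinuous and the equilibria may form singular sets.

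We state our result from the coordinate-wise viewpoint of Hendrickx, Gerencsér and Fidan [1]. They consider a single trajectory along which each coordinate separately improves an energy, with no assumption on what generates it. They select an extremal accumulation point and show that, near it, each coordinate either has an asymptotically vanishing gradient entry or asymptotically stops moving. Since
$$
\partial_jV=(G-\ell_j)/|y|,
$$
Condition (1) implies $\dot y_j\,\partial_jV\ge0$ for every $j$, which is their condition for the energy $-V$. Our main theorem is an exact, finite-time analogue of their dichotomy. Their proof needs a positive semi-definite quadratic energy. Ours uses comparisons with semialgebraic curves, a technique that comes from the study of gradient flows [8], [9].

Section II proves the stabilization result, and Section III applies it to Harris's conjecture.

## II. Stabilization result

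All constants, including those in $O(\cdot)$, may depend on the trajectory.

**Theorem 1.** *Let $y$ be an absolutely continuous trajectory with $|y(t)|=t$ that satisfies (1). Then:*

*(a) There are a time $t_0$ and a set $S\subseteq\{1,\dots,n\}$ such that, on $[t_0,\infty)$, we have $\ell_j(y(t))=0$ for $j\in S$, and $y_j$ is constant for $j\notin S$.*

*(b) $G(y(t))=O(1/t)$, and $V(y(t))$ is within $O(1/t)$ of its limit.*

The theorem makes no convexity or nondegeneracy assumption. It does not claim that $y(t)/t$ converges, which already fails for constant $f$.

The proof uses the following standard facts [10], [11]. Semialgebraic sets may have arbitrary real coefficients.

- **(F1)** Sets and functions defined by first-order formulas from semialgebraic data are semialgebraic. A point can be selected semialgebraically from each nonempty member of a semialgebraic family of sets.
- **(F2)** A semialgebraic function $h(t)$ has a Puiseux expansion at infinity. For large $t$ it is therefore $C^1$, and either constant or with nonvanishing derivative. If it is not eventually zero, then $h'/h\to0$. If it has a finite limit, then $h'=O(t^{-1-\epsilon})$ for some $\epsilon>0$.
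- **(F3)** Given finitely many semialgebraic sets and functions in the plane, some half-plane $\{t>a\}$ splits into finitely many graphs of semialgebraic functions of $t$ and the open *bands* that they delimit. Each piece is contained in or disjoint from each set. Each function is $C^1$ and of constant sign on each band in its domain.
- **(F4)** Every point in the closure of a semialgebraic set is the limit of a semialgebraic curve in that set.

*Proof of Theorem 1.* The formula for $\partial_jV$ shows that every absolutely continuous curve $\theta$ in $\mathbb R^n_+$ with $|\theta(t)|=t$ satisfies, almost everywhere,
$$
t\,\frac{d}{dt}V(\theta)=G(\theta)-\sum_j\dot\theta_j\,\ell_j(\theta). \tag{2}
$$
Let $v(t)=V(y(t))$. By (1) and (2), $v$ is $C^1$ and $t\dot v=G(y)$. Hence (a) implies (b): for $t\geq t_0$ we have $G(y(t))=t^{-1}\sum_{j\notin S}y_j(t_0)\ell_j(y(t))$, the lags are bounded, and the bound on $v$ follows by integration.

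To prove (a), we first show that $v$ coincides with a semialgebraic function for large $t$. Let $y^\infty=\lim_{t\to\infty} y(t)\in[0,\infty]^n$. Let $\phi(s)=s/(1+s)$, with $\phi(\infty)=1$. The map $\phi$ and inequalities between vectors are applied entrywise. We need three lemmas.

**Lemma 2.** *Let $\Lambda\in[0,\infty]^n$. Suppose that a semialgebraic set $Y\subseteq\mathbb R^n_+$ contains a sequence $z^k\le\Lambda$ with $z^k\to\Lambda$ and $|z^k|\to\infty$. Then $Y$ contains a $C^1$ semialgebraic curve $\theta(t)$, defined for large $t$, such that $|\theta(t)|=t$ and, for each $j$, either $\theta_j\equiv\Lambda_j$ or $\dot\theta_j>0$.*

*Proof.* Apply (F4) to $\phi(Y\cap\{z\le\Lambda\})$ at the point $\phi(\Lambda)$. This gives a curve $\theta\le\Lambda$ in $Y$ that tends to $\Lambda$. Some entry of $\Lambda$ is infinite, so we can parametrize the end of the curve by $t=|\theta|$. Each $\theta_j$ tends to $\Lambda_j$ without exceeding it, and (F2) gives the alternative. ∎

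Lemma 2 applies with $\Lambda=y^\infty$ to every semialgebraic set that the trajectory visits at arbitrarily large times. Along the resulting curve, each term of the sum in (2) is nonnegative.

**Lemma 3.** *For every semialgebraic function $W(t)$, the sign of $v(t)-W(t)$, taken in $\{-1,0,1\}$, is eventually constant.*

*Proof.* For $|z|$ large, put
$$
\xi(z)=V(z)-W(|z|),\qquad D(z)=G(z)/|z|-W'(|z|).
$$
Suppose that the trajectory visits $Y=\{\xi\ne0,\ D\le-|\xi|\}$ at arbitrarily large times, and let $\theta$ be the curve given by Lemma 2. By (2), the nonzero semialgebraic function $h=\xi(\theta)$ satisfies $h'\le D(\theta)\le-|h|$. This contradicts $h'/h\to0$.

For large $t$, the function $g=v-W$ therefore satisfies $g'=D(y)>-|g|$ whenever $g\neq0$. So $e^tg$ increases while $g>0$, and $e^{-t}g$ increases while $g<0$. It follows that $g$ stays positive once it is positive, and cannot pass from zero to a negative value. Its sign is thus eventually nondecreasing, and hence eventually constant. ∎

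Say that a planar set *contains the tail* if it contains $(t,v(t))$ for all large $t$. By Lemma 3 and (F3), for every semialgebraic planar set, either the set or its complement contains the tail. Applying this to superlevel sets shows that every bounded semialgebraic function whose domain contains the tail has a limit along it.

The next lemma replaces $y(t)$ by a point that depends only on $t$ and $v(t)$. The choice of the limit point is essential. It has to be approached from below in every coordinate.

**Lemma 4.** *There are $\Lambda\in[0,\infty]^n$ and a semialgebraic map $\Theta(t,u)$, whose domain contains the tail, such that*
$$
0\le\Theta(t,u)\le\Lambda,\qquad |\Theta(t,u)|=t,\qquad V(\Theta(t,u))=u.
$$
*Moreover, $\Theta(t,v(t))\to\Lambda$, and $G(\Theta(t,v(t)))\le G(y(t))$ for large $t$.*

*Proof.* Let $\lambda=\phi(y^\infty)$. For $0<\rho<1$, consider the compact set
$$
K(t,u,\rho)=\{z\ge0:\ |z|=t,\ V(z)=u,\ \lambda_j-\rho\le\phi(z_j)\le\lambda_j\ \ \forall j\}.
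$$
When it is nonempty, let $\gamma(t,u,\rho)$ be the minimum of $G$ on it, and let $M(t,u,\rho)$ be a semialgebraically selected minimizer. The function $\gamma$ is nonincreasing in $\rho$. For fixed $\rho$ and large $t$ we have $y(t)\in K(t,v(t),\rho)$, so
$$
\gamma(t,v(t),\rho)\le G(y(t)). \tag{3}
$$
The limit $L(\rho)=\lim_{t\to\infty}\phi(M(t,v(t),\rho))$ exists, and $\lambda_j-\rho\le L_j(\rho)\le\lambda_j$.

We claim that each $L_j$ satisfies a polynomial equation. (This is an elementary case of the Marker–Steinhorn theorem [12].) The graph of $\phi(M_j)$ is described by sign conditions on finitely many polynomials in $(t,u,\rho,s)$. Fix $(t,u)$ and multiply those that are not identically zero in $(\rho,s)$. The product is a nonzero polynomial whose degree is bounded independently of $(t,u)$. It vanishes on the graph of $\rho\mapsto\phi(M_j(t,u,\rho))$, since otherwise this graph would contain an open set. Normalize its coefficients and pass to a convergent subsequence along the tail. We obtain a nonzero polynomial $Q_j$ with $Q_j(\rho,L_j(\rho))=0$ for all $\rho$.

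On some interval $(0,\bar\rho)$, the vector $L(\rho)$ is therefore always the value at $\rho$ of one of finitely many continuous semialgebraic maps. For one of these maps $\beta$, the set $E=\{\rho:L(\rho)=\beta(\rho)\}$ is uncountable in every neighborhood of $0$. By (F2), applied in the variable $1/\rho$, each $\beta_j$ tends to $\lambda_j$ as $\rho\to0$ and is at most $\lambda_j$ near $0$. After reducing $\bar\rho$, each $\beta_j$ is either identically $\lambda_j$ or strictly decreasing.

Only countably many points of $E$ are isolated from the right. We can thus choose $\rho_0\in E\cap(0,\bar\rho)$ and a strictly decreasing sequence $\rho_m\to\rho_0$ in $E\cap(0,\bar\rho)$. Define $\Lambda$ by $\phi(\Lambda)=L(\rho_0)$. Let $\Theta(t,u)$ be a semialgebraically selected maximizer of $\sum_j\phi(z_j)$ on the compact set
$$
K'(t,u)=\{0\le z\le\Lambda:\ |z|=t,\ V(z)=u,\ G(z)\le\gamma(t,u,\rho_0)\}.
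$$

Fix $m\geq1$. For large $t$, the point $z=M(t,v(t),\rho_m)$ belongs to $K'(t,v(t))$. Indeed, the bound on $G(z)$ follows from $\rho_m>\rho_0$. If $\beta_j\equiv\lambda_j$, then $z_j\le y_j^\infty=\Lambda_j$. Otherwise $L_j(\rho_m)<L_j(\rho_0)$, and $z_j<\Lambda_j$ for large $t$. The domain of $\Theta$ therefore contains the tail, and
$$
\liminf_{t\to\infty}\sum_j\phi(\Theta_j(t,v(t)))\ge\sum_jL_j(\rho_m).
$$
As $m\to\infty$, the right side tends to $\sum_j\phi(\Lambda_j)$. Since $\Theta\le\Lambda$, this proves $\Theta(t,v(t))\to\Lambda$. The last assertion follows from (3). ∎

Suppose now, for a contradiction, that $v$ is not eventually equal to a semialgebraic function. By Lemma 3 and (F3), the tail lies in an open band $B$ on which $\Theta$ is $C^1$. We may shrink $B$ so that any finitely many semialgebraic functions have constant signs on it, and we do so first for the derivatives $\partial_u\Theta_j$.

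For $(t,u)\in B$ and $\sigma\in\mathbb R$, apply (2) to the curve $s\mapsto\Theta(s,u+\sigma(s-t))$ at $s=t$. This gives
$$
t\sigma=G(\Theta)-\sum_j\ell_j(\Theta)\,d_j(\sigma),\qquad\text{where } d_j(\sigma)=\partial_t\Theta_j+\sigma\,\partial_u\Theta_j. \tag{4}
$$
Comparing the coefficients of $\sigma$ shows that $J=\{j:\partial_u\Theta_j<0\}$ is nonempty. For $j\in J$, let $\sigma_j=-\partial_t\Theta_j/\partial_u\Theta_j$, so that $d_j(\sigma)\ge0$ exactly when $\sigma\le\sigma_j$. Shrink $B$ so that $\sigma_k=\min_{j\in J}\sigma_j$ on $B$ for a fixed $k\in J$, and so that $G(\Theta)-t\sigma_k$ has constant sign on $B$.

We determine this sign by applying Lemma 2 to $Y=\Theta(B)$ and the point $\Lambda$. The resulting curve has the form $\theta(t)=\Theta(t,w(t))$ with $w=V(\theta)$. At the point $(t,w(t))\in B$ we have $d_j(\dot w)=\dot\theta_j\ge0$ for every $j$, and in particular $\dot w\le\sigma_k$. Raising $\sigma$ from $\dot w$ to $\sigma_k$ keeps every $d_j(\sigma)$ nonnegative: for $j\in J$ by the choice of $k$, and for $j\notin J$ because $d_j$ is nondecreasing. By (4), $t\sigma_k\le G(\Theta)$ at this point, and hence on all of $B$.

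Along the tail, Lemma 4 now gives
$$
\dot v=G(y)/t\ \ge\ G(\Theta)/t\ \ge\ \sigma_k ,
$$
so $\Theta_k(t,v(t))$ is eventually nonincreasing. On the other hand, $\Theta_k<\Lambda_k$ on the open set $B$, because $\Theta_k\le\Lambda_k$ and $\partial_u\Theta_k\ne0$. This contradicts $\Theta_k(t,v(t))\to\Lambda_k$.

We conclude that $v(t)=W(t)$ for large $t$, with $W$ semialgebraic. Consider the semialgebraic set
$$
Y=\{z:\ V(z)=W(|z|),\ \ G(z)=|z|\,W'(|z|),\ \ z_j<y_j^\infty\text{ and }\ell_j(z)>0\text{ for some }j\}.
$$
If the trajectory visited $Y$ at arbitrarily large times, Lemma 2 would give a curve $\theta$ in $Y$, and (2) would give $\sum_j\dot\theta_j\ell_j(\theta)=0$. But all terms of this sum are nonnegative, and the index in the definition of $Y$ gives a positive one.

The trajectory thus eventually avoids $Y$, while it satisfies the two equalities defining $Y$. For large $t$, every $j$ therefore has $y_j(t)=y_j^\infty$ or $\ell_j(y(t))=0$. This proves (a) with $S=\{j:y_j(t)<y_j^\infty\text{ for all }t\}$. ∎

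The time $t_0$ comes from arguments by contradiction, and the proof gives no estimate for it.

### The case of unit steps

The discrete analogue of (1) is
$$
y(t+1)=y(t)+b(t),\qquad b(t)\ge0,\quad |b(t)|=1,\quad b_j(t)\,\ell_j(y(t))=0\ \ \forall j, \tag{5}
$$
for $t=1,2,\dots$, with $|y(1)|=1$. Identity (2) also gives rates in this setting. Write $v_t=V(y(t))$ and $G_t=G(y(t))$.

**Theorem 5.** *Under (5), $v_t$ converges to a limit $v^*$, and $e_t=v^*-v_t$ satisfies $-C/t\le e_t\le C\log t/t$ for some $C$ and all $t\ge2$. Moreover,*
$$
\sum_{s=t}^{2t}G_s=O(\log t)\qquad\text{and}\qquad G_t=O\big(\sqrt{\log t/t}\big). \tag{6}
$$

*Proof.* Taylor's formula gives
$$
v_{t+1}-v_t=G_t/(t+1)+O(t^{-2}). \tag{7}
$$
Since $v_t$ is bounded and $G_t\ge0$, the limit $v^*$ exists and $e_t\ge-C/t$.

If $v^*$ is the minimum of $f$ on the unit simplex, then $e_t\le0$. Otherwise, for small $e>0$, let $p(e)$ be a semialgebraically selected minimizer of $G$ among the points of the simplex where $f=v^*-e$. Applying (2) to $\theta(t)=t\,p(1/t)$ gives
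$$
G(p(1/t))=\frac1t+\sum_j\dot\theta_j\,\ell_j(\theta).
$$
By (F2), each nonnegative function $\theta_j$ either is eventually nondecreasing or has derivative $O(t^{-1-\epsilon})$. Hence $G(p(e))\ge e-Ce^{1+\epsilon}$.

With $a_t=\max(e_t,0)$, equation (7) then yields, for large $t$,
$$
a_{t+1}\le a_t\Big(1-\frac{1-Ca_t^{\epsilon}}{t+1}\Big)+\frac C{t^2}.
$$
Since $a_t\to0$, this first gives $a_t=O(t^{-1/2})$. Substituting that bound, and enlarging $C$, gives
$$
(t+1)a_{t+1}\le(1+Ct^{-1-\epsilon/2})\,ta_t+C/t,
$$
and so $ta_t=O(\log t)$.

Summing (7) from $t$ to $2t$ proves the first bound in (6). Finally, $|G_{s+1}-G_s|=O(1/s)$. For a small constant $c>0$ we thus have $G_s\ge G_t/2$ whenever $t\le s\le t+ctG_t$, and this range lies in $[t,2t]$. The first bound then gives $tG_t^2=O(\log t)$. ∎

## III. Application to fictitious play in potential games

### A. Problem

Consider players $1,\dots,N$ with finite action sets $A_i$ and payoffs $U_i$. The game is a *weighted potential game* if there are a function $P$ and weights $\omega_i>0$ such that
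$$
U_i(a_i,a_{-i})-U_i(a_i',a_{-i})=\omega_i\big(P(a_i,a_{-i})-P(a_i',a_{-i})\big)
$$
for all players and actions. We extend $P$ multilinearly to mixed profiles $x=(x_1,\dots,x_N)$. The *Nash gap* is
$$
\operatorname{gap}(x)=\sum_i\Big(\max_{a_i}P(a_i,x_{-i})-P(x)\Big).
$$
Its $i$th term is the largest gain that player $i$ can obtain by deviating, divided by $\omega_i$. It vanishes exactly on the set $\mathcal N$ of Nash equilibria.

A *continuous-time fictitious play* is an absolutely continuous path of mixed profiles $x(t)$, $t\ge1$, such that for every $i$ and almost every $t$,
$$
b_i(t):=\frac d{dt}\big(t\,x_i(t)\big)\quad\text{is a mixed best response to }x_{-i}(t).
$$
In the time variable $\log t$, this is the best-response dynamics. We measure convergence in payoff terms by the Nash gap, and in strategy terms by the distance to $\mathcal N$. Harris's conjecture is then that $\operatorname{gap}(x(t))$ and $\operatorname{dist}(x(t),\mathcal N)$ are both $O(1/t)$ along every such path.

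An equilibrium is *regular* if no unused action is a best response and the indifference equations on its support have a nonsingular Jacobian. A game is regular if all its equilibria are. Almost every potential game is regular [13].

### B. Convergence in continuous time

**Theorem 6.** *Let $x$ be any continuous-time fictitious play of a finite weighted potential game. Then:*

*(a) There are a time $t_0$ and sets $S_i\subseteq A_i$ such that, from $t_0$ on, player $i$ uses only actions in $S_i$, and every action in $S_i$ is a best response at all times.*

*(b) $\operatorname{gap}(x(t))=O(1/t)$, and $P(x(t))$ is within $O(1/t)$ of its limit.*

*(c) $\operatorname{dist}(x(t),\mathcal N)=O(t^{-\alpha})$ for some $\alpha>0$ that depends only on the game. One can take $\alpha=1$ if $N=2$ or if the game is regular.*

*Proof.* Index the coordinates by the pure profiles $a\in\prod_iA_i$. For a vector $p$ with these coordinates, let $x_1,\dots,x_N$ be its marginals, and define the polynomial $f(p)=P(x_1,\dots,x_N)$. Then $\partial_af(p)=\sum_iP(a_i,x_{-i})$. Thus $\ell_a=0$ exactly when each $a_i$ is a best response, and $G=\operatorname{gap}$. The trajectory
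$$
y(t)=\bigotimes_ix_i(1)+\int_1^t\bigotimes_ib_i(s)\,ds
$$
has marginals $t\,x_i(t)$ and satisfies (1). Theorem 1 gives (a) and (b), with $S_i$ the projection of $S$ on $A_i$.

The functions $\operatorname{gap}$ and $\operatorname{dist}(\cdot,\mathcal N)$ are continuous and semialgebraic on a compact set, and they have the same zeros. Łojasiewicz's inequality [10, §2.6] gives $\operatorname{dist}(\cdot,\mathcal N)\le C\operatorname{gap}^{\alpha}$ for some $\alpha>0$. This proves the first claim in (c).

Suppose that $N=2$. Let $\mathcal E$ be the set of profiles for which, for both players, $x_i$ is supported in $S_i$ and every action in $S_i$ is a best response. Then $\mathcal E\subseteq\mathcal N$. With two players, these conditions form a finite system of linear equalities and inequalities. By (a), $x(t)$ satisfies all of them for $t\ge t_0$, except for the support equations, which it violates by $O(1/t)$. In particular, $\mathcal E$ contains the accumulation points of $x$ and is nonempty. Hoffman's bound [14] states that the distance to the nonempty solution set of a fixed linear system is at most a constant times the violation. Hence $\operatorname{dist}(x(t),\mathcal E)=O(1/t)$.

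Suppose finally that the game is regular, and let $x^*\in\mathcal N$. For each player, take the probabilities of the actions unused at $x^*$, and the payoff differences between one used action and the other used actions. By regularity, these functions together form a system of local coordinates centered at $x^*$. Each of them is $O(\operatorname{gap})$ near $x^*$, because the unused actions remain worse than a best response by a fixed amount and the used actions keep probabilities bounded away from zero. So $\|x-x^*\|=O(\operatorname{gap}(x))$ near $x^*$. The set $\mathcal N$ is therefore finite, and (b) completes the proof. ∎

For regular games, this extends the rate in [5], [6] to all initial conditions and all solutions, including those that converge to mixed equilibria. Part (a) also excludes perpetual cycling. If there are arbitrarily large times at which every player has a unique best response, then each $S_i$ is a singleton, and from $t_0$ on the players play one fixed pure equilibrium.

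### C. Slow convergence with three players

The exponent in Theorem 6(c) cannot be made independent of the game. Our example encodes repeated squaring, the standard source of small Łojasiewicz exponents.

**Theorem 7.** *For every $m\ge1$, there are a three-player game with identical payoffs, a continuous-time fictitious play $x$, and a constant $c>0$ such that $\operatorname{dist}(x(t),\mathcal N)\ge c\,t^{-1/2^m}$ for all $t\ge1$.*

*Proof.* Player 1 has actions $0,\dots,m+1$, played with probabilities $p_k$. Player 2 has actions $0,\dots,m$, played with probabilities $q_k$. Let $\mathcal F$ consist of the $2m$ functions
$$
p_k-q_k,\qquad p_kq_k-p_{k+1},\qquad k=1,\dots,m.
$$
Each is affine in $p$ and in $q$ separately, so it is the expectation of a function of the two players' actions. Player 3 has an action $(g,\pm)$ for each $g\in\mathcal F$ and each sign. When this action is played, the common expected payoff is $\pm g(p,q)-p_{m+1}$.

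Let player 3 mix uniformly at all times. Set
$$
p_k(t)=(Kt)^{-2^{k-m-1}}\quad(1\le k\le m+1),\qquad q_k(t)=p_k(t)\quad(1\le k\le m),
$$
where $K$ is large enough that $\sum_{k\ge1}p_k(1)\le1$, and put the remaining probabilities on the actions $0$. We have
$$
\frac d{dt}(tp_k)=(1-2^{k-m-1})\,p_k\in[0,p_k]\qquad(1\le k\le m+1).
$$
Thus $b_1(t)$ and $b_2(t)$ are probability vectors, and $b_1(t)$ gives no weight to action $m+1$.

All functions in $\mathcal F$ vanish along the path, so player 3 is indifferent. Against the uniform mixture, the payoff is $-p_{m+1}$. Player 2 is therefore indifferent, and every action of player 1 other than $m+1$ is a best response. The path is thus a fictitious play.

Now take an equilibrium in which the strategy of player 3 is within a small distance $\delta>0$ of the uniform one. Player 3 then uses both signs for every $g$, so all $g\in\mathcal F$ vanish. Action $m+1$ is strictly worse for player 1 than action $0$, so $p_{m+1}=0$. The relations $p_k^2=p_{k+1}$ give $p_1=0$. Hence $\operatorname{dist}(x(t),\mathcal N)\ge\min(\delta,p_1(t))$, and $p_1(t)=(Kt)^{-1/2^m}$. ∎

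Adding players who do not affect the payoff gives the same conclusion for every $N\ge3$. Theorems 6 and 7 together decide the conjecture. It holds in payoff terms for every number of players, and it holds in strategy terms for all $N$-player games exactly when $N\le2$.

### D. Convergence in discrete time

In classical fictitious play,
$$
(t+1)\,x_i(t+1)=t\,x_i(t)+b_i(t),
$$
where $b_i(t)$ is any best response to $x_{-i}(t)$.

**Theorem 8.** *Along every discrete-time fictitious play of a finite weighted potential game, $\operatorname{gap}(x(t))=O(\sqrt{\log t/t})$. If $N=2$, then $\operatorname{gap}(x(t))=O(\log t/t)$.*

*Proof.* The construction in the proof of Theorem 6, with sums in place of integrals, gives a sequence satisfying (5). The first claim is then part of Theorem 5, whose notation we keep.

Let $N=2$, and write $P(x)=x_1^TAx_2$, $X_t=t\,x_1(t)$ and $Y_t=t\,x_2(t)$. Define
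$$
m_t=\max_a(AY_t)_a+\max_a(A^TX_t)_a=tG_t+2tv_t.
$$
Because both players best respond, $X_{t+1}^TAY_{t+1}-X_t^TAY_t=m_t+O(1)$. For $s<t$, the vectors $X_t-X_s$ and $Y_t-Y_s$ are nonnegative and each has total mass $t-s$. Hence
$$
\begin{aligned}
2\big(X_t^TAY_t-X_s^TAY_s\big)&=(X_t-X_s)^TA(Y_s+Y_t)+(X_s+X_t)^TA(Y_t-Y_s)\\
&\le(t-s)(m_s+m_t).
\end{aligned}
$$
Put $\mu_t=m_t-2v^*t=tG_t-2te_t$. There is thus a constant $C$ such that $|\mu_{t+1}-\mu_t|\le C$ and, for all $s<t$,
$$
\sum_{r=s}^{t-1}\mu_r\le(t-s)\Big(\frac{\mu_s+\mu_t}2+C\Big). \tag{8}
$$

Fix a large $t$. By the first bound in (6) and the lower bound on $e_t$, there is a level $h_0=O(\log t)$ such that $\mu\le h_0$ at some time before $t$ and at some time in $[t,2t]$. Suppose that $\mu_t>h_0$. For $h_0\le h<\mu_t$, let $s<t<s'$ be the times nearest to $t$ at which $\mu\le h$, and let $n(h)=s'-s-1\ge1$. Since $\mu_s\ge h-C$, inequality (8) on $[s,s']$ gives
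$$
\sum_{s<r<s'}(\mu_r-h)\le C(n(h)+1)+C\le3C\,n(h).
$$
All terms on the left are positive, so $n(h+6C)\le n(h)/2$ whenever $h+6C<\mu_t$. As $n(h_0)\le2t$, we obtain $\mu_t\le h_0+6C(1+\log_2 2t)$. In all cases, $tG_t=\mu_t+2te_t\le O(\log t)$ by Theorem 5. ∎

The two-player bound is optimal up to the logarithm, since a strictly dominated action with positive initial weight keeps the gap above a constant times $1/t$.

## IV. Conclusion

We have shown that Condition (1) splits the coordinates, in finite time, into those that are frozen and those whose lag is zero. For continuous-time fictitious play in weighted potential games, the set of actions in use therefore stabilizes and the Nash gap decays at the rate that Harris conjectured. The distance to equilibrium decays at that rate with two players and in regular games, but not in general.

Several questions remain. We do not know whether the logarithm in Theorem 8 is necessary, or whether the two-player discrete rate extends to more players. It would also be useful to describe how the stabilization time depends on the game and on the path. Finally, our proof uses the algebraic nature of the energy throughout, and one may ask how much of Theorem 1 survives for other smooth energies.

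## References

[1] J. M. Hendrickx, B. Gerencsér and B. Fidan, "Trajectory convergence from coordinate-wise decrease of quadratic energy functions, and applications to platoons," arXiv:1903.00290, 2019.

[2] G. W. Brown, "Iterative solution of games by fictitious play," in *Activity Analysis of Production and Allocation*, Wiley, 1951.

[3] D. Monderer and L. S. Shapley, "Fictitious play property for games with identical interests," *J. Econom. Theory*, vol. 68, 1996.

[4] C. Harris, "On the rate of convergence of continuous-time fictitious play," *Games Econom. Behav.*, vol. 22, 1998.

[5] B. Swenson and S. Kar, "On the exponential rate of convergence of fictitious play in potential games," in *Proc. Allerton Conf.*, 2017.

[6] B. Swenson, R. Murray and S. Kar, "On best-response dynamics in potential games," *SIAM J. Control Optim.*, vol. 56, 2018.

[7] I. Panageas, N. Patris, S. Skoulakis and V. Cevher, "Exponential lower bounds for fictitious play in potential games," in *Proc. NeurIPS*, 2023.

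[8] K. Kurdyka, "On gradients of functions definable in o-minimal structures," *Ann. Inst. Fourier*, vol. 48, 1998.

[9] K. Kurdyka, T. Mostowski and A. Parusiński, "Proof of the gradient conjecture of R. Thom," *Ann. of Math.*, vol. 152, 2000.

[10] J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[11] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge Univ. Press, 1998.

[12] D. Marker and C. Steinhorn, "Definable types in o-minimal theories," *J. Symbolic Logic*, vol. 59, 1994.

[13] B. Swenson, R. Murray and S. Kar, "Regular potential games," *Games Econom. Behav.*, vol. 124, 2020.

[14] A. J. Hoffman, "On approximate solutions of systems of linear inequalities," *J. Res. Nat. Bur. Standards*, vol. 49, 1952.
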